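\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\Y}{\mathsf Y}

\begin{document}

\title{Global regularity for two-dimensional hydroelastic waves with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a deep two-dimensional perfect fluid covered by a massless Euler--Bernoulli plate. Combining a paradifferential modified energy with bilinear interaction Morawetz estimates, we show that the conserved energy controls the growth of all higher norms. Consequently, all irrotational data in $H^\infty(\R)$ generate global smooth solutions. No smallness, localization or damping is assumed.
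\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This article addresses the question of whether waves under an elastic sheet can form singularities. The fluid is two-dimensional, inviscid, incompressible, irrotational and infinitely deep. The sheet obeys the Euler--Bernoulli law, and its inertia is neglected. This is a standard model for flexural-gravity waves under floating ice; see for instance \cite{PVB}.

At time $t$ the fluid fills $\Omega_t=\{y<\eta(t,x)\}$, with boundary $\Gamma_t$. Its velocity is the gradient of a harmonic function $\phi$, and its pressure is determined by
\[
\phi_t+\tfrac12|\nabla\phi|^2+gy+p=0 .
\]
The boundary moves with the fluid, and
\[
p=\eta_{xxxx}-\sigma\eta_{xx}\quad\text{on }\Gamma_t .
\]
Here $g>0$ is the gravity and $\sigma>-2\sqrt g$ is the tension of the sheet, so that
\[
\K=\partial_x^4-\sigma\partial_x^2+g
\]
is positive. Let $\psi$ be the trace of $\phi$, and let $G(\eta)\psi=(\phi_y-\eta_x\phi_x)|_{y=\eta}$ be the Dirichlet--Neumann operator. In the variables of Zakharov and Craig--Sulem \cite{Z,CS}, the system is
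\begin{equation}\label{HW}
\left\{
\begin{aligned}
&\eta_t=G(\eta)\psi,\\
&\psi_t+\K\eta+\frac12\psi_x^2-\frac12\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{1+\eta_x^2}=0,
\end{aligned}\right.\qquad x\in\R .
\end{equation}
A \emph{smooth solution} is one which is continuous in time with values in $H^\infty\times H^\infty$. Such solutions conserve the energy
\[
\mathcal E=\frac12\int\psi\,G(\eta)\psi+\eta\,\K\eta\,dx .
\]

\subsection{The equations in complex form}
We set
\[
W=\psi_x-iG(\eta)\psi,\qquad R=V-iB=\frac{W}{1+i\eta_x}.
\]
Then $R$ is the trace of the holomorphic function $\phi_x-i\phi_y$. We split
\[
W=W^0-iQ,\qquad W^0=\psi_x-i|D|\psi,\qquad Q=G(\eta)\psi-|D|\psi .
\]
The function $W^0$ has only negative frequencies, and $Q$ is real. With
\[
u=\K^{\frac12}\eta+i|D|^{\frac12}\psi,\qquad \omega(\xi)=\sqrt{|\xi|(\xi^4+\sigma\xi^2+g)},
\]
the system \eqref{HW} gives
\begin{equation}\label{ueq}
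(\partial_t+i\omega(D))u=N:=\K^{\frac12}Q-\frac i2|D|^{\frac12}\Re\frac{W^2}{1+i\eta_x}.
\end{equation}
The dispersion has order $\frac52$ and the quadratic terms have order $\frac32$. When $g=\sigma=0$, the scaling critical space for $u$ is $\dot H^{-\frac12}$. The energy controls $u$ in $L^2$, so it is subcritical. However, it only places the surface velocity in $H^{-\frac12}$, whereas the classical energy estimates require a Lipschitz velocity.

\subsection{Some earlier results on hydroelastic waves}
Most work on the Cauchy problem for massless sheets uses a nonlinear bending law, as in Plotnikov--Toland \cite{PT}. Ambrose--Siegel \cite{AS} proved local well-posedness, and Liu--Ambrose \cite{LA} added the mass of the sheet. Wan--Yang \cite{WY} lowered the required regularity by the modified energy method, to a level which is still well above the energy space.

Global results are available when the Euler--Bernoulli plate has positive mass, so that $\eta_{tt}$ is added to the pressure law. Alazard--Kukavica--Tuffaha \cite{AKT} constructed global weak solutions, and Alazard--Shao--Yang \cite{ASY} proved global well-posedness in the energy space. Wang--Yang \cite{WaY} treated a damped plate. The result of \cite{ASY} is the closest to ours. There the inertia puts $\eta_t$ in $L^2$ and reduces the system to a semilinear equation of Schr\"odinger type. Neither feature survives in \eqref{HW}. To our knowledge, global regularity for \eqref{HW} was open even for small data in $H^\infty$.

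Our starting point is the paradifferential modified energy method. It grew out of Hunter--Ifrim--Tataru \cite{HIT} and the balanced cubic estimates of Ai--Ifrim--Tataru \cite{AIT}. Wan \cite{Wan} carried it over to gravity-capillary waves. As in \cite{Wan}, we remove the quadratic interactions by normal forms in which the low frequency slope of the surface is kept as a para-coefficient.

\subsection{The main results}
Let $f_\lambda$, $\lambda=1,2,4,\dots$, be the Littlewood--Paley pieces of $f$. We measure regularity by
\[
\A_s=\sup_\lambda\lambda^s\big(\lambda^2\|\eta_\lambda\|_{L^2}+\lambda^{-\frac12}\|W_\lambda\|_{L^2}\big).
\]
The index $s$ counts the derivatives above the energy space.

\begin{theorem}\label{t:apriori}
Let $s>0$ and $E>0$. There is $C=C(s,E,g,\sigma)$ such that every smooth solution of \eqref{HW} with $\mathcal E\le E$ satisfies
\[
\A_s(t)\le Ce^{C|t|}(1+\A_s(0))
\]
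on its interval of existence.
\end{theorem}

Together with a local theory, this gives the following result.

\begin{theorem}\label{t:global}
For all real $\eta_0,\psi_0\in H^\infty(\R)$, the system \eqref{HW} has a unique smooth solution on $\R\times\R$ with data $(\eta_0,\psi_0)$.
\end{theorem}

The modified energy method alone does not reach the energy space. The normal form leaves cubic terms of order $\frac12$, so the natural control norm is $\|u\|_{L^2_tC^{1/4}}$. Even a lossless Strichartz estimate would need $u\in H^{1/8}$ to bound it. We close the gap as follows.
\begin{itemize}
\item We expand $G(\eta)$ around the low frequency part of the surface, instead of around the flat surface as in \cite{CS}. The terms are explicit, and the error depends only on the energy. This permits large slopes.
\item Interactions of waves with different group velocities are controlled by bilinear $L^2$ estimates, which come from interaction Morawetz identities \cite{CKSTT,PV}. The idea of bootstrapping such estimates, uniformly under translations, is due to Ifrim--Tataru \cite{IT}. Ifrim--Pineau--Tataru \cite{IPT} recently used interaction Morawetz estimates for three-dimensional gravity waves.
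\item The interaction of waves with the same group velocity is a real potential plus a null form. A cancellation of this kind underlies the low regularity bounds of Christ--Colliander--Tao and Koch--Tataru \cite{CCT,KTa} for the cubic Schr\"odinger equation.
\end{itemize}
We do not prove uniqueness in the energy space. The proof does not cover the periodic problem or the nonlinear bending law of \cite{PT}.

\subsection{The plan of the article}
Section \ref{s:DN} contains the bounds for the Dirichlet--Neumann operator. Section \ref{s:boot} sets up the bootstrap argument and the multilinear estimates. In Section \ref{s:NF} we construct the normal form and prove the modified energy estimate. The Strichartz and bilinear estimates are in Section \ref{s:disp}, and the theorems are proved in Section \ref{s:proof}. Appendix \ref{s:local} provides the local theory.

\section{Bounds for the Dirichlet--Neumann operator}\label{s:DN}
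The letters $\lambda,\mu,m,\Lambda$ denote dyadic numbers $\ge1$. The projections $P_\lambda f=f_\lambda$ have smooth, real, even symbols, supported in $\lambda/2\le|\xi|\le2\lambda$ for $\lambda\ge2$ and in $|\xi|\le2$ for $\lambda=1$. We write $f_{\le\nu}=\sum_{\mu\le\nu}f_\mu$, and $P^+$ for the projection to positive frequencies. In this section $\eta,\psi\in H^\infty$ and $\mathcal E\le E$. Constants may depend on $E,g,\sigma$.

We use two known facts. By \cite[Theorem 3.12]{ABZ2},
\begin{equation}\label{DN}
\|G(\eta)f\|_{H^{r-1}}\le C(\|\eta\|_{H^{r'}})\|f\|_{H^r},\qquad r'>\tfrac32,\quad \tfrac12\le r\le r'.
\end{equation}
The shape derivative is given by \cite{La,ABZ1}
\begin{equation}\label{shape}
\frac d{d\tau}\Big|_{\tau=0}G(\eta+\tau\zeta)\psi=-G(\eta)(B\zeta)-\partial_x(V\zeta).
\end{equation}
The operator $G(\eta)$ is symmetric. Flattening the domain by $y\mapsto y-\eta(x)$ and using the Dirichlet principle gives
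\begin{equation}\label{coerc}
\int\psi\,G(\eta)\psi\,dx=\|\nabla\phi\|^2_{L^2(\Omega)}\approx\|\psi\|_{\dot H^{1/2}}^2,\qquad \|W\|_{H^{-1/2}}\lesssim\|\psi\|_{\dot H^{1/2}},
\end{equation}
with constants depending on $\|\eta_x\|_{L^\infty}$. Finally, let $F$ be holomorphic in $\Omega$ and let $\chi F,F\nabla\chi$ be integrable. Then Stokes' theorem gives
\begin{equation}\label{stokes}
\Big|\int_\Gamma\chi F\,dz\Big|\le2\|F\,\bar\partial\chi\|_{L^1(\Omega)} .
\end{equation}

\subsection{Bounds at the energy level}
\begin{lemma}\label{l:energy}
A smooth solution satisfies
\begin{gather}
\|\eta\|_{H^2}+\|u\|_{L^2}+\|W\|_{H^{-1/2}}+\|\psi_t\|_{H^{-2}}\lesssim1,\label{basic}\\
\|W(t)-W(t')\|_{H^{-2}}\lesssim|t-t'|^{\frac35},\qquad |t-t'|\le1.\label{holder}
\end{gather}
\end{lemma}
\begin{proof}
The first three bounds follow from \eqref{coerc}. Taking $F=(\phi_x-i\phi_y)^2$ and $\chi=\chi(x)$ in \eqref{stokes}, we get $|\int\chi W^2(1+i\eta_x)^{-1}dx|\lesssim\|\chi_x\|_{L^\infty}$. This proves the bound for $\psi_t$.

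Let primes denote values at time $t'$, and let $\zeta=\eta-\eta'$. Splitting at frequency $|t-t'|^{-2/5}$ and using \eqref{basic},
\[
\|\zeta\|_{H^{1/2}}+\|\psi-\psi'\|_{H^{-1}}\lesssim|t-t'|^{\frac35}.
\]
Let $G_\tau,V_\tau,B_\tau$ correspond to the pair $(\eta'+\tau\zeta,\psi')$. By \eqref{shape},
\[
\int\chi\,\big(G(\eta)\psi-G(\eta')\psi'\big)\,dx=\int(\psi-\psi')G(\eta)\chi\,dx+\int_0^1\!\!\int\zeta\,(V_\tau\chi_x-B_\tau G_\tau\chi)\,dx\,d\tau .
\]
Functions in $H^1$ are multipliers of $H^{\pm1/2}$. Hence $V_\tau,B_\tau$ are bounded in $H^{-1/2}$, by \eqref{coerc}. Also $\|G_\tau\chi\|_{H^1}\lesssim\|\chi\|_{H^2}$, by \eqref{DN}. So the right side is $O(|t-t'|^{3/5}\|\chi\|_{H^2})$, and \eqref{holder} follows.
\end{proof}

\subsection{Expansion around the low frequency surface}
Fix $0<\gamma\le\frac1{10}$. At each scale $\lambda$ we define
\begin{equation}\label{Ydef}
\nu=\lambda^{1-\gamma},\quad \ell=\eta_{\le\nu},\quad h=\eta-\ell,\quad \Y=\frac1{1+i\ell_x},\quad Y=\Y_{\le\lambda^{1-\gamma/2}} .
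\end{equation}
For large $\lambda$ we have $\lambda\|h\|_{L^\infty}\le\lambda^{-1/4}$. Since $\|\partial_x^j\Y\|_{L^\infty}\lesssim\nu^j$, the difference $\Y-Y$ and its derivatives decay faster than any power of $\lambda$ in $L^\infty$. Below, $(\partial_xY)^k$ is the $k$-th power of the operator $f\mapsto\partial_x(Yf)$.

\begin{lemma}\label{l:taylor}
For each $M$ there is $n$ such that, for large $\lambda$,
\begin{equation}\label{taylor}
P^+Q_\lambda=-i\sum_{k=1}^n\frac{(-i)^k}{k!}P^+P_\lambda(\partial_xY)^k(h^kW)+O_{L^2}(\lambda^{-M}).
\end{equation}
\end{lemma}
\begin{proof}
Let $\|\varphi\|_{L^2}=1$, with $\hat\varphi$ supported in $[-2\lambda,-\lambda/2]$. Then $\varphi$ is entire. Writing $\varphi(\cdot+\zeta)$ as a convolution of $\varphi$ with a kernel whose spectrum lies in $[-4\lambda,-\lambda/4]$, we get
\begin{equation}\label{phistar}
|\varphi(x+\zeta)|\lesssim\lambda e^{\lambda\Im\zeta/4}\varphi^*(x),\qquad|\zeta|\le1,\quad\Im\zeta\le2/\lambda,
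\end{equation}
where $\varphi^*=\langle x\rangle^{-2}*|\varphi|$ is bounded in $L^2$.

The function $Z(\zeta)=\zeta+i\ell(\zeta)$ is also entire. On the strip $|\Im\zeta|<1/\nu$ we have $|\ell''|\lesssim\nu^{1/2}$. Thus $\Re Z'\ge\frac12$ there, so $Z$ is injective on the strip. By the contraction principle,
\begin{equation}\label{inverse}
Z^{-1}(Z(x)+w)=x+\Y(x)w+O(\nu^{-\frac12}|w|),\qquad x\in\R,\quad |w|\le\frac1{2\nu}.
\end{equation}
So $\tilde\varphi=\varphi\circ Z^{-1}$ is holomorphic in the union of these discs, which contains $\Gamma$.

Let $\theta$ be a cutoff supported in $(-\frac14,\frac14)$ and equal to $1$ on $[-\frac18,\frac18]$. Put $\chi=\theta(\nu(y-\ell(x)))\tilde\varphi$. In $\Omega$, the function $\bar\partial\chi$ is supported where $y-\ell(x)\le-\frac1{8\nu}$. Since $\Re\Y\gtrsim1$, \eqref{inverse} shows that $\Im Z^{-1}\le-c/\nu$ there. By \eqref{phistar} and \eqref{stokes} with $F=\phi_x-i\phi_y$,
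\[
\Big|\int W(x)\,\tilde\varphi(Z(x)+ih(x))\,dx\Big|\lesssim\lambda^2e^{-c\lambda^\gamma}.
\]
We expand in powers of $h$. We have $\tilde\varphi^{(k)}(Z(x))=(\Y\partial_x)^k\varphi(x)$. Cauchy's estimate on the disc of radius $1/\lambda$ bounds this by $Ck!\lambda^{k+1}\varphi^*(x)$. Since $\lambda|h|\le\lambda^{-1/4}$ and $h_x$ is bounded, the terms with $k>n$ sum to $O_{H^1}(\lambda^{2-n/4})$. Using $W\in H^{-1/2}$ and integrating by parts, we find for large $n$
\[
\int\varphi\sum_{k=0}^n\frac{(-i)^k}{k!}(\partial_x\Y)^k(h^kW)\,dx=O(\lambda^{-M}).
\]
Since $h^kW$ is bounded in $H^{-1/2}$, we may replace $\Y$ by $Y$. As $P^+W=-iP^+Q$, this is \eqref{taylor}.
\end{proof}

\section{The bootstrap argument and multilinear bounds}\label{s:boot}
In Sections \ref{s:boot}--\ref{s:disp} we fix $s>0$ and a smooth solution on $[0,T]$, $T\le1$, with $\mathcal E\le E$. The space $L^pL^q$ is $L^p([0,T];L^q(\R))$. We put
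\[
b=\frac1{100},\qquad\beta=\frac{11}{20}.
\]
The number $\gamma>0$ is small depending on $s$, and $M=(s+10)/\gamma$. The notation $\lambda^{a+}$ stands for $\lambda^{a+C\gamma}$ with $C$ depending only on $s$. For a parameter $A\ge1$ we use the frequency envelope $c_\lambda=\min(1,A\lambda^{-s})$. It satisfies
\[
\lambda^{-s}\le c_\lambda\le1,\qquad c_\lambda\le c_\mu\le(\lambda/\mu)^sc_\lambda\quad\text{for }\mu\le\lambda .
\]
Implicit constants, and the meaning of ``large $\lambda$'', may depend on $s,E,g,\sigma$ and on the constant $K$ below. They never depend on $A$, $T$ or the solution.

\subsection{The bootstrap assumptions}
Let $\kappa>0$ be a small absolute constant. For $\lambda\ge2$ we write $P_\lambda=\sum_IP_I$ with $P_I=\theta_I(D)P_\lambda$. Here the $\theta_I$ are dilates of a fixed finite, real, smooth partition of unity. Each $\theta_I$ is supported in an interval $I$ with center $\xi_I$ and length at most $\kappa|\xi_I|$. We call $I$ a \emph{window} at frequency $\lambda$, and write $u_I=P_Iu$.

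The \emph{waves} of frequency $\lambda\ge2$ are the functions $u_I$, the function $q_\lambda=\lambda^{-1/2}Q_\lambda$, and their conjugates. The waves of frequency $1$ are $\eta_1$, $W_1$ and $\bar W_1$. We write $U_\lambda$ for any wave of frequency $\lambda$. Two waves are \emph{parallel} if, up to conjugation, they are $u_I$ and $u_J$ with
\[
|\xi_I-\xi_J|\le\sqrt\kappa\,\max(|\xi_I|,|\xi_J|).
\]
Otherwise they are \emph{transversal}. In particular, $U_\mu$ and $U_\lambda$ are transversal if $\mu\le\lambda/8$.

Let $f^{x_0}(x)=f(x+x_0)$. We assume that, for all waves and all $x_0$,
\begin{align}
\|U_\lambda\|_{L^\infty L^2}&\le Kc_\lambda,\label{B1}\\
\|U_\lambda\|_{L^4L^\infty}&\le\lambda^bc_\lambda,\label{B2}\\
\|U_\mu^{x_0}U_\lambda\|_{L^2L^2}&\le\lambda^{-\beta}c_\mu c_\lambda&&\text{for transversal waves, }\mu\le\lambda,\label{B3}\\
\||D|^{\frac12}(u_I\bar u_J^{x_0})\|_{L^2L^2}&\le\lambda^{2b}c_\lambda^2&&\text{for $I$ at frequency $\lambda$, }\tfrac12\le\xi_I/\xi_J\le2 .\label{B4}
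\end{align}

\begin{proposition}\label{p:boot}
Assume \eqref{B1}--\eqref{B4}. There is $\lambda_0$ such that, for $\lambda\ge\lambda_0$, the bounds \eqref{B2}--\eqref{B4} hold with an extra factor $\frac12$, and
\begin{equation}\label{B1better}
\|U_\lambda\|_{L^\infty L^2}\le\|U_\lambda(0)\|_{L^2}+c_\lambda .
\end{equation}
\end{proposition}

The proof is completed in Section \ref{s:disp}. We record one consequence of the assumptions:
\begin{equation}\label{B5}
\|U_\mu^{x_0}U_\lambda\|_{L^4L^2}\lesssim\lambda^b(\mu/\lambda)^{\frac14}c_\mu c_\lambda,\qquad\mu\le\lambda .
\end{equation}
For $\mu>\lambda/8$ this follows from \eqref{B1} and \eqref{B2}. Otherwise we interpolate \eqref{B3} with the $L^\infty L^2$ bound given by Bernstein's inequality.

\subsection{Monomials}
We write $L$ for any multilinear expression
\[
L(f_1,\dots,f_n)=\int f_1^{x_1}\cdots f_n^{x_n}\,d\pi(x_1,\dots,x_n),
\]
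where the measure $\pi$ has total variation $O(1)$. A multiplier $a(D)$ of order $r$ localized at frequency $\lambda$ has the form $\lambda^rL$, and
\begin{equation}\label{comm}
[a(D),f]\,v=\lambda^{r-1}L(f_x,v).
\end{equation}
In particular, $\mu^2\eta_\mu$ and $\mu^{-1/2}W_\mu$ are finite sums of terms $L(U_\mu)$.

A \emph{monomial} of degree $k$ and \emph{size} $S$ is an expression
\[
S\,L(f_1,\dots,f_j,U_{\mu_1},\dots,U_{\mu_k}),\qquad\mu_1\ge\dots\ge\mu_k,
\]
with \emph{coefficients} $f_i=O_{L^\infty L^\infty}(1)$. The coefficients are \emph{slow at scale} $\Lambda$ if their spectra lie in $|\xi|\lesssim\Lambda^{1-\gamma/2}$. In a sum of monomials associated with a frequency $\lambda$, the number of terms with a given $\mu_1$ will always be at most a power of $\log(2\lambda\mu_1)$. All our bounds are uniform under translations, so monomials can be estimated as if they were products.

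A function $\mathcal C$ is a \emph{correction at frequency $\mu$} if
\begin{gather}
\|\mathcal C\|_{L^\infty L^2}+\|\mathcal C\|_{L^4L^\infty}\lesssim\mu^{-\frac14}c_\mu,\qquad\|\mathcal C\|_{L^4L^2}\lesssim\mu^{-\frac23}c_\mu,\label{C1}\\
\|\mathcal C^{x_0}U_\lambda\|_{L^2L^2}\lesssim\mu^{-\frac1{10}}\lambda^{-\beta}c_\mu c_\lambda\qquad\text{for }\mu\le\lambda\le\mu^{1/\gamma}.\label{C2}
\end{gather}

\begin{lemma}\label{l:corr}
The following are corrections at frequency $\mu$:
\begin{enumerate}
\item sums of quadratic monomials with $\mu_1\gtrsim\mu^{1-\gamma}$ and size $\mu^{0+}(\mu_1\mu_2)^{-1/2}$;
\item linear monomials with $\mu_1\approx\mu$ and size $\mu^{-1}$;
\item functions of frequency $\lesssim\mu$ which are $O_{L^\infty L^2}(\mu^{-M})$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) we have $c_{\mu_1}\lesssim\mu^{0+}c_\mu$. By Bernstein's inequality, $\mu_2^{-1/2}U_{\mu_2}$ is bounded, so each term is a linear monomial of size $\mu^{0+}\mu_1^{-1/2}$. This gives the first bound in \eqref{C1}. With \eqref{B3}, it also gives \eqref{C2} for the terms with $\mu_1\le\lambda/8$. By \eqref{B5}, each term is $O_{L^4L^2}(\mu_1^{-3/4+b+}c_\mu)$. This gives the second bound in \eqref{C1}. With \eqref{B2}, it also gives \eqref{C2} for the terms with $\mu_1>\lambda/8$. The same splitting proves (2), and (3) follows from the choice of $M$.
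\end{proof}

Let $I$ be a window at a large frequency $\lambda$. We call $F$ \emph{perturbative} if
\begin{align}
\|F\|_{L^{4/3}L^2}&\lesssim\lambda^{\frac12+3b}c_\lambda,\label{P1}\\
\|F\,u_I\|_{L^1L^1}&\lesssim\lambda^{-b}c_\lambda^2.\label{P2}
\end{align}
For example, terms which are $O_{L^{4/3}L^2}(\lambda^{-b}c_\lambda)$ are perturbative.

For a cubic monomial put $\Lambda=\max(\lambda,\mu_1)$. The monomial is \emph{admissible at frequency $\lambda$} if its coefficients are slow at scale $\Lambda$ and its size satisfies
\begin{equation}\label{adm}
S\lesssim\Lambda^{0+}\,\lambda\,\min(\lambda,\mu_3)^{-\frac12}.
\end{equation}
It is \emph{resonant} if its three waves and $u_I$ are pairwise parallel.

\begin{lemma}\label{l:cubic}
Let $F$ be a sum of admissible monomials. Then $P_IF$ satisfies \eqref{P1}. If none of them is resonant, then $P_IF$ is perturbative.

A sum of cubic monomials with $\mu_1\approx\lambda$, $\mu_2\le\lambda^{3/4}$ and size $\lambda^{1+}$ is perturbative, even if its coefficients are not slow.
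\end{lemma}
\begin{proof}
We discard the monomials annihilated by $P_I$. Then $\mu_1\approx\Lambda$ and $c_{\mu_1}\lesssim c_\lambda$. We use the following observation twice: if three frequencies have nearly the same modulus, then any signed sum of them has comparable modulus.

If $U_{\mu_1}$ is transversal to one of the other two waves, then \eqref{B3} and \eqref{B2} bound the monomial in $L^{4/3}L^2$ by $\lambda\Lambda^{-\beta+b+}c_\lambda$. Otherwise the observation shows that all $\mu_j\approx\lambda$, and \eqref{B1}, \eqref{B2} give the bound $\lambda^{1/2+2b+}c_\lambda$. Summing, we get \eqref{P1}.

For \eqref{P2}, order $\lambda,\mu_1,\mu_2,\mu_3$ as $m_1\ge\dots\ge m_4$. Then $m_1\approx m_2\approx\Lambda$. Suppose first that $m_4\le\epsilon m_1$, with $\epsilon$ a small absolute constant. We claim that the four waves form two transversal pairs, each containing a frequency $\approx\Lambda$. This is clear if $m_3\le m_2/8$. If not, the three highest frequencies are comparable and nearly add up to zero. By the observation, two of these three waves are transversal, and we pair the third with the lowest wave. This proves the claim. Using \eqref{B3} twice, we get the bound $\lambda\Lambda^{-2\beta+}c_\lambda^2$, which is acceptable since $2\beta=\frac{11}{10}$.

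If $m_4>\epsilon m_1$, then all frequencies are $\approx\lambda$ and $S\lesssim\lambda^{1/2+}$. For a nonresonant monomial we use \eqref{B3} for one pair and \eqref{B5} for the other. This gives $\lambda^{1/2-\beta+b+}c_\lambda^2=\lambda^{-4b+}c_\lambda^2$.

In the last assertion the two transversal pairs are given, and the same estimates apply.
\end{proof}

\section{Paradifferential normal form and modified energy estimate}\label{s:NF}

\subsection{The paradifferential form of the equation}
The function $Y$ in \eqref{Ydef} is a slow coefficient at scale $\lambda$. We have $\Y-1=-i\Y\ell_x$ and $\partial\Y=-i\Y^2\partial\ell_x$, while $\eta_t=-\Im W$. Therefore
\begin{equation}\label{Yder}
Y-1,\quad Y_x,\quad\lambda^{-\frac32}Y_t\quad\text{have the form}\quad\sum_{\mu\le\lambda^{1-\gamma}}L(f,U_\mu).
\end{equation}
The coefficients $f$ may be taken slow, because of the projection in the definition of $Y$.

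\begin{lemma}\label{l:q}
For large $\lambda$ we have $q_\lambda=q^{[2]}_\lambda+q^{[3]}_\lambda+O_{L^\infty L^2}(\lambda^{-M})$, where
\[
q_\lambda^{[2]}=-2\lambda^{-\frac12}\Re P^+P_\lambda\partial_x(YhW).
\]
Both $q^{[2]}_\lambda$ and $q^{[3]}_\lambda$ are sums of quadratic monomials with $\mu_1\ge\lambda^{1-\gamma}$ and size $\lambda^{1/2+}\mu_1^{-3/2}$. In $q^{[2]}_\lambda$ the coefficients are slow and $\mu_1\gtrsim\lambda$. In $q^{[3]}_\lambda$ one coefficient is $O_{L^4L^\infty}(\lambda^{-1+b+})$. In particular, $q_\lambda$ is a correction at frequency $\lambda$.
\end{lemma}
\begin{proof}
We use $Q_\lambda=2\Re P^+Q_\lambda$ and \eqref{taylor}, where every derivative acts at frequency $\approx\lambda$. Decompose $h^kW$ dyadically. Let $m>\lambda^{1-\gamma}$ be the highest frequency among the factors $h$, and let $m'$ be the frequency of $W$. Then $m'\lesssim\max(m,\lambda)\le\lambda^\gamma m$. We regard the remaining $k-1$ factors $\lambda h$ as coefficients. They are bounded, and they are $O_{L^4L^\infty}(\lambda^{-1+b+})$ by \eqref{B2}. The size is $\lambda^{1/2}m^{-2}(m')^{1/2}$, as required. The last assertion follows from Lemma \ref{l:corr}.
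\end{proof}

\begin{lemma}\label{l:N}
For large $\lambda$ we have
\[
P_\lambda N=P_\lambda N^{[2]}+P_\lambda N^{[3]}+O_{L^{4/3}L^2}(\lambda^{-\frac14}c_\lambda),
\]
where $N^{[3]}$ is a sum of admissible monomials and, with $Y,h$ taken at scale $\lambda$,
\begin{equation}\label{N2}
N^{[2]}=-2\K^{\frac12}\Re P^+\partial_x(YhW)-\frac i2|D|^{\frac12}\Re\big(YW_{\le64\lambda}^2\big).
\end{equation}
The term $P_\lambda N^{[2]}$ is a sum of quadratic monomials with slow coefficients, $\mu_1\gtrsim\lambda$ and size $\lambda^{3+}\mu_1^{-3/2}$. Moreover,
\begin{equation}\label{Nbounds}
\|P_\lambda N\|_{L^{4/3}L^2}\lesssim\lambda^{\frac32+b+}c_\lambda,\qquad\|P_\lambda(N-N^{[2]})\|_{L^{4/3}L^2}\lesssim\lambda^{\frac12+3b}c_\lambda .
\end{equation}
\end{lemma}
\begin{proof}
Consider first $\K^{1/2}Q_\lambda$, with the notation of the previous proof. The term $k=1$ of \eqref{taylor} gives the first term of \eqref{N2}. The term $k=2$ is $P_\lambda$ applied to
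\begin{equation}\label{cubic1}
\K^{\frac12}\Re\big(iP^+(\partial_xY)^2(h^2W)\big).
\end{equation}
It consists of cubic monomials of size $\lambda^{1/2+}$, which are admissible. For $k\ge3$ we put $W_{m'}$ and two factors $\lambda h$ in $L^4L^\infty$. In $L^{4/3}L^2$ this gives
\[
\sum_{m,m'}\lambda^3m^{-2}(m')^{\frac12+b}\lambda^{-2+2b+}c_m\lesssim\lambda^{-\frac12+3b+}c_\lambda .
\]

Next consider $\lambda^{1/2}P_\lambda\big(W_mW_{m'}(1+i\eta_x)^{-1}\big)$ with $m\ge m'$. Let $\Lambda=\lambda$ if $m\le64\lambda$, and $\Lambda=m$ otherwise. With $\Y,h$ taken at scale $\Lambda$,
\[
\frac1{1+i\eta_x}=\Y-i\Y^2h_x-\frac{\Y^2h_x^2}{1+i\eta_x}.
\]
Since $\|h_x\|_{L^4L^\infty}\lesssim\Lambda^{-1+b+}c_\Lambda$, the last term contributes $O_{L^{4/3}L^2}(\lambda^{1/2}\Lambda^{-1+3b+}c_\lambda)$. In the other two we may replace $\Y$ by $Y$. The middle term contributes
\begin{equation}\label{cubic2}
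\frac i2|D|^{\frac12}\Re\big(iY^2h_xW_mW_{m'}\big),
\end{equation}
which consists of admissible monomials of size $\lambda^{1/2}\Lambda^{0+}$. For $m\le64\lambda$ the first term gives the second term of \eqref{N2}.

It remains to treat $\lambda^{1/2}P_\lambda(YW_mW_{m'})$ for $m>64\lambda$. Here $m'\ge m/8$. The product $W^0_mW^0_{m'}$ does not contribute, because both factors have negative frequencies. So one factor is $Q_m$ or $Q_{m'}$, and we expand it by Lemma \ref{l:q}. The part $q^{[2]}$ gives admissible monomials of size $\lambda^{1/2}\Lambda^{0+}$. The rest of $q$ is $O_{L^2L^2}(\Lambda^{-2+2b+}c_\Lambda)$, and contributes $O_{L^{4/3}L^2}(\lambda^{1/2}\Lambda^{-1+3b+}c_\lambda)$.

The size of the monomials in $P_\lambda N^{[2]}$ is read off from \eqref{N2}. Then \eqref{Nbounds} follows from \eqref{B5} and Lemma \ref{l:cubic}.
\end{proof}

Note that the resonant monomials in $N^{[3]}$ all come from \eqref{cubic1} and \eqref{cubic2}.

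\subsection{The normal form transformation}
Fix a window $I$ at a large frequency $\lambda$. With $Y$ at scale $\lambda$ and $\rho=\lambda^\gamma$, define real functions $V^\flat,B^\flat$ by
\[
V^\flat-iB^\flat=YW_{\le\rho}.
\]
By \eqref{Yder} and \eqref{B3}, for $\mu\approx\lambda$ and $f\in\{V^\flat,B^\flat\}$ we have
\begin{equation}\label{flat}
\|f\|_{L^\infty L^\infty}\lesssim\lambda^{0+},\qquad\|fU_\mu^{x_0}\|_{L^2L^2}+\|f_xU_\mu^{x_0}\|_{L^2L^2}\lesssim\lambda^{-\beta+}c_\lambda .
\end{equation}
A \emph{null term} is a sum of $O(1)$ expressions
\begin{equation}\label{null}
\lambda^{-\frac12+}\int\partial_x\big(u_{J_1}^{x_1}\bar u_{J_2}^{x_2}\big)\,u_{J_3}^{x_3}\,d\pi,\qquad|\xi_{J_k}-\xi_I|\le C\sqrt\kappa\,\lambda,
\end{equation}
where $\pi$ has total variation $O(1)$ and $C$ is an absolute constant.

\begin{proposition}\label{p:NF}
There is a correction $\mathcal C_I$ at frequency $\lambda$, with spectrum in $I$, such that $v_I=u_I+\mathcal C_I$ solves
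\begin{equation}\label{veq}
(\partial_t+i\omega(D))v_I=F_I:=-V^\flat\partial_xu_I+i\Theta u_I+F^{null}+F^{pert}.
\end{equation}
Here $\Theta$ is real with $\|\Theta\|_{L^2L^\infty}\lesssim\lambda^{1/2+2b}$, $F^{null}$ is a null term, and $F^{pert}$ is perturbative.
\end{proposition}
\begin{proof}
We start from Lemma \ref{l:N}, and in \eqref{N2} we substitute
\[
W=W_{\le\rho}+\sum_{\mu>\rho}\big(W^0_\mu-i\mu^{\frac12}q_\mu\big).
\]
The term with two factors $W_{\le\rho}$ is annihilated by $P_I$. The other terms are treated in (i)--(iii) below. There we set aside all admissible monomials, which are treated in (iv).

\medskip
\textbf{(i) Terms containing a factor $q_\mu$.}
These are monomials in $q_\mu$ and a wave $U_{\mu'}$, of size $\lambda^{1+}\mu^{1/2}$. We have $\max(\mu,\mu')\gtrsim\lambda$ and $\mu'\lesssim\max(\lambda,\mu)$. We expand $q_\mu$ by Lemma \ref{l:q}. The error $O(\mu^{-M})$ is perturbative, since $\mu>\lambda^\gamma$. What remains are cubic monomials of size
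\begin{equation}\label{size1}
\lambda^{1+}\mu^{1+}m^{-\frac32},
\end{equation}
where $m$ is the higher frequency in the inner monomial. Those coming from $q^{[2]}_\mu$ are admissible, because $m\gtrsim\mu$. For those coming from $q^{[3]}_\mu$ there are two cases. If $m\le\lambda^{3/4}$, then $\mu'\approx\lambda$ and the last part of Lemma \ref{l:cubic} applies. If $m>\lambda^{3/4}$, we put the two inner waves and the small coefficient in $L^4L^\infty$. This gives $O_{L^{4/3}L^2}(\lambda^{1+}m^{-3/2+3b+}c_\lambda)$, which is perturbative after summation.

\medskip
\textbf{(ii) The remaining terms containing $W_{\le\rho}$.}
These add up to
\[
-P_I\K^{\frac12}\big(\partial_x(V^\flat\eta)+|D|(B^\flat\eta)\big)-iP_I|D|^{\frac12}\big(V^\flat\psi_x-B^\flat|D|\psi\big).
\]
By \eqref{comm} and \eqref{flat}, this equals
\begin{equation}\label{lowhigh}
-V^\flat\partial_xu_I-P_I(B^\flat|D|\bar u)+O_{L^2L^2}(\lambda^{-\beta+}c_\lambda).
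\end{equation}
We keep the transport term. The second term is removed by a version of Alinhac's good unknown, as in \cite{La,ABZ1}. Since $W$ is only H\"older continuous in time, we mollify it first. Extend $W_{\le\rho}$ to be constant in time on each side of $[0,T]$, and let $\tilde W$ be its mollification at the time scale $\lambda^{-5/2}$. By \eqref{holder},
\begin{equation}\label{moll}
\|\tilde W-W_{\le\rho}\|_{L^\infty W^{1,\infty}}\lesssim\lambda^{-\frac32+},\qquad\|\tilde W_t\|_{L^\infty L^\infty}\lesssim\lambda^{1+}.
\end{equation}
Put $\tilde B=-\Im(Y\tilde W)$ and
\[
\mathcal C^\flat=P_I\Big(\tilde B\,\frac{|D|}{2i\omega(D)}\bar u\Big).
\]
This is a correction, by Lemma \ref{l:corr}(2). The difference $(\partial_t+i\omega(D))\mathcal C^\flat-P_I(B^\flat|D|\bar u)$ is a sum, over $\mu\approx\lambda$, of terms
\[
\lambda L(\tilde B-B^\flat,U_\mu),\qquad\lambda^{-\frac32}L(\tilde B_t,U_\mu),\qquad L(\tilde B_x,U_\mu),\qquad\lambda^{-\frac32}L(\tilde B,P_\mu\bar N).
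\]
The first three are $O_{L^2L^2}(\lambda^{-1/2+}c_\lambda)$, by \eqref{moll}, \eqref{Yder} and \eqref{B3}. By \eqref{B5} and \eqref{moll} we have $\|\tilde B^{x_0}u_I\|_{L^4L^2}\lesssim\lambda^{-1/4+b+}c_\lambda$. Together with \eqref{Nbounds}, this shows that the fourth is perturbative.

\medskip
\textbf{(iii) Terms containing only $h$ and $W^0$.}
Write $u^+=u$ and $u^-=\bar u$. These terms have the form
\begin{equation}\label{quad}
P_I\,a(D)\big[f\,\mathcal T(u^{\pm}_{\mu_1},u^{\pm}_{\mu_2})\big],\qquad f\in\{Y,\bar Y\},\quad\mu_1\ge\mu_2>\rho,\quad\mu_1\gtrsim\lambda .
\end{equation}
Here $a$ has order zero, and $\mathcal T$ is a bilinear multiplier with output frequency $\approx\lambda$. In $P^+P_\lambda(YhW^0)$ the factor $h$ carries the highest frequency, up to a constant, because $W^0$ has negative frequencies. Hence, for both parts of \eqref{N2}, the size of $\mathcal T$ is $\lambda^3\mu_1^{-2}\mu_2^{1/2}$.

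The resonance function is $\Phi=\omega(\xi_1+\xi_2)\mp\omega(\xi_1)\mp\omega(\xi_2)$. The moduli of the three frequencies are $\zeta,\zeta',\zeta+\zeta'$, where $\zeta\le\zeta'$ are large. Since $\omega(\xi)\sim\xi^{5/2}$ and $\omega'(\xi)\sim\frac52\xi^{3/2}$,
\[
|\Phi|\ge\omega(\zeta+\zeta')-\omega(\zeta')-\omega(\zeta)\gtrsim\zeta(\zeta')^{\frac32}\approx\min(\lambda,\mu_2)\,\mu_1^{\frac32}.
\]
For every choice of signs we also have $|\partial_\zeta^j\partial_{\zeta'}^k\Phi|\lesssim|\Phi|\zeta^{-j}(\zeta')^{-k}$. Multiplying the symbol of $\mathcal T$ by $i/\Phi$ therefore gives a bilinear form $\tilde{\mathcal T}$ of size
\begin{equation}\label{size2}
S=(\mu_1\mu_2)^{-\frac12}(\lambda/\mu_1)^2 .
\end{equation}
Let $\mathcal C^\sharp$ be the sum of the terms \eqref{quad} with $\mathcal T$ replaced by $\tilde{\mathcal T}$. It is a correction, by Lemma \ref{l:corr}(1). We define $\mathcal C_I=\mathcal C^\flat+\mathcal C^\sharp$.

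By construction, $(\partial_t+i\omega(D))\mathcal C^\sharp$ cancels \eqref{quad}. It leaves terms of two kinds.

In the first kind, the derivative falls on the para-coefficient, giving $f_t\tilde{\mathcal T}+i[\omega(D),f]\tilde{\mathcal T}$. By \eqref{comm} and \eqref{Yder}, these are cubic monomials of size $\lambda^{3/2}S$. They are admissible. They are nonresonant, since they contain a wave of frequency at most $\lambda^{1-\gamma}$.

In the second kind, one input $u_\mu$ is replaced by $P_\mu N$. Let $\mu'$ be the frequency of the other input, and apply Lemma \ref{l:N} at frequency $\mu$. The quadratic part gives cubic monomials of size
\begin{equation}\label{size3}
S\mu^{3+}m^{-\frac32}\lesssim S\mu^{\frac32+}\lesssim\mu_1^{0+}\lambda\,(\mu')^{-\frac12},
\end{equation}
where $m\gtrsim\mu$ is the higher inner frequency. These are admissible. For the rest of $P_\mu N$ we use \eqref{Nbounds}. With Bernstein's inequality for $U_{\mu'}$, its contribution in $L^{4/3}L^2$ is at most $(\lambda/\mu_1)^2\mu_1^{3b}c_\lambda$. By \eqref{B5}, its product with $u_I$ is bounded in $L^1L^1$ by
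\[
S\mu^{\frac12+3b}c_\mu\sup_{x_0}\|U^{x_0}_{\mu'}u_I\|_{L^4L^2}\lesssim(\lambda/\mu_1)^2\mu_1^{4b}\lambda^{-\frac14}c_\lambda^2 .
\]
So it is perturbative.

\medskip
\textbf{(iv) The cubic terms.}
By Lemma \ref{l:cubic}, only the resonant monomials remain. They have size $\lambda^{1/2+}$, and their coefficients are functions $Y,\bar Y$ at scales $\lesssim\lambda$. We replace these coefficients by $1$. The error satisfies \eqref{P1}, by \eqref{B2}. By \eqref{Yder}, it contains a fourth wave of frequency $\lesssim\lambda^{1-\gamma}$. Using \eqref{B3} once and \eqref{B2} twice, its product with $u_I$ is $O_{L^1L^1}(\lambda^{1/2-\beta+2b+}c_\lambda^2)$. So the error is perturbative.

We are left with trilinear multipliers in $u,\bar u$. All inputs are in windows near $\xi_I$ and the output is in $I$, so exactly one input is conjugated. These multipliers come from \eqref{cubic1}, \eqref{cubic2}, and from the compositions in (i) and (iii), which have an intermediate frequency $\mu$ with $\rho<\mu\lesssim\lambda$.

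Suppose that the inner pair in a composition is $(u,\bar u)$. By \eqref{size1}, \eqref{size2} and \eqref{size3} with $m\approx\lambda$, the size is at most $\lambda^{-1/2+}\mu$. The inner product is projected by $P_\mu$, and $\mu P_\mu$ has the form $L\partial_x$. So these terms add up to a null term.

In all other cases any intermediate frequency is close to $2\xi_I$. The symbol is then smooth at scale $\lambda$ and has size $\lambda^{1/2}$. We claim that it is purely imaginary. In terms of $u,\bar u$, the functions $\eta$, $ih_x$ and $W^0$ have real symbols. Both $\partial_x$ and multiplication by $i$ exchange real and imaginary symbols. Conjugation, $P^+$, $\K^{1/2}$, $|D|^{1/2}$ and our cutoffs preserve each type. Hence, with $Y=1$ and $W$ replaced by $W^0$, the terms $q^{[2]}$, \eqref{N2}, \eqref{cubic1} and \eqref{cubic2} have imaginary symbols. Consequently $-iq^{[2]}$ and $\mathcal C^\sharp$ have real symbols. The claim follows.

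Thus each remaining term acts on $\hat u(\xi_1)\overline{\hat u(\xi_2)}\hat u(\xi_3)$ by a symbol
\[
i\,p_I(\xi_1-\xi_2+\xi_3)\,n(\xi_1,\xi_2,\xi_3).
\]
Here $p_I$ is the symbol of $P_I$, and $n$ is real, of size $\lambda^{1/2}$, and supported where all $\xi_j$ are near $\xi_I$. Let $n_0(\xi)=n(\xi,\xi,\xi)$. Let $\theta$ be a real cutoff near $\xi_I$ which equals $1$ on the support of $n_0$. Put
\[
\Theta=\Re\big(n_0(D)u\cdot\overline{\theta(D)u}\big).
\]
It satisfies the required bound, by \eqref{B2}. After subtracting $i\Theta u_I$, the symbol vanishes on $\xi_1=\xi_2=\xi_3$. It therefore equals $(\xi_1-\xi_2)n_1+(\xi_3-\xi_2)n_2$, where $n_1,n_2$ are smooth at scale $\lambda$, of size $\lambda^{-1/2}$, and supported near $(\xi_I,\xi_I,\xi_I)$. This is a null term. Summing over the $O(1)$ terms of this type completes the proof.
\end{proof}

\subsection{The modified energy estimate}
Our modified energy is $\|v_I\|^2_{L^2}$. The source in its local conservation law is $r_I=2\Re(\bar v_IF_I)$. We also need to test this source against weights, so we define
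\[
\|r\|_*=\sup\Big\{\Big|\int_0^T\!\!\int r\chi\,dx\,dt\Big|:\ \|\chi\|_{L^\infty L^\infty}+\|\chi_x\|_{L^\infty L^1}\le1\Big\}.
\]

\begin{proposition}\label{p:energy}
For large $\lambda$ and $t\in[0,T]$,
\begin{align}
\|F_I\|_{L^{4/3}L^2}&\lesssim\lambda^{\frac12+3b}c_\lambda,\label{E1}\\
\big|\|v_I(t)\|_{L^2}^2-\|v_I(0)\|_{L^2}^2\big|&\lesssim\lambda^{-b}c_\lambda^2,\label{E2}\\
\|r_I\|_*&\lesssim\lambda^{4b}c_\lambda^2.\label{E3}
\end{align}
\end{proposition}
\begin{proof}
By \eqref{flat}, \eqref{B2} and \eqref{B4}, the first three terms of $F_I$ are bounded in $L^{4/3}L^2$ by $\lambda^{1-\beta+}c_\lambda$, $\lambda^{1/2+2b}c_\lambda$ and $\lambda^{3b+}c_\lambda$. This gives \eqref{E1}. By \eqref{E1} and \eqref{C1}, $\|\mathcal C_IF_I\|_{L^1L^1}\lesssim\lambda^{-b}c_\lambda^2$. Since $\Theta$ is real, and $V^\flat_x|u_I|^2$ is controlled by \eqref{flat}, we obtain
\[
r_I=-\partial_x(V^\flat|u_I|^2)+2\Re(\bar u_IF^{null})+O_{L^1L^1}(\lambda^{-b}c_\lambda^2).
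\]
We have $\|V^\flat|u_I|^2\|_{L^1L^\infty}\lesssim\lambda^{2b+}c_\lambda^2$ and $\|u_IF^{null}\|_{L^1L^1}\lesssim\lambda^{3b+}c_\lambda^2$. This proves \eqref{E3}.

For \eqref{E2} we integrate $r_I$ over $[0,t]\times\R$. The first term drops out. In the second we share the derivative in \eqref{null} between the two pairs. By \eqref{B4},
\[
\lambda^{-\frac12+}\Big|\int_0^t\!\!\int\partial_x(u_{J_1}^{x_1}\bar u_{J_2}^{x_2})\,u_{J_3}^{x_3}\bar u_I\,dx\,dt\Big|\lesssim\lambda^{-\frac12+4b+}c_\lambda^2 .\qedhere
\]
\end{proof}

\section{Strichartz and bilinear estimates}\label{s:disp}

\subsection{Estimates on short time intervals}
The next lemma uses the subdivision argument of Koch--Tzvetkov \cite{KTz}.

\begin{lemma}\label{l:str}
Let $I$ be a window at a large frequency $\lambda$, and let $\frac12\le\xi_I/\xi_J\le2$. Then
\[
\|v_I\|_{L^4L^\infty}\lesssim\lambda^{\frac{3b}4}c_\lambda,\qquad\||D|^{\frac12}(v_I\bar v_J^{x_0})\|_{L^2L^2}\lesssim\lambda^{\frac{3b}2}c_\lambda^2 .
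\]
\end{lemma}
\begin{proof}
We have $\omega''\approx\lambda^{1/2}$ on the convex hull of $I\cup J$. Hence free waves $v,w$ with spectra in $I,J$ and unit $L^2$ norms satisfy
\[
\|v\|_{L^4L^\infty}\lesssim\lambda^{-\frac18},\qquad\||D|^{\frac12}(v\bar w)\|_{L^2L^2}\lesssim\lambda^{-\frac14}.
\]
The first bound follows from the dispersive decay $(\lambda^{1/2}|t|)^{-1/2}$ by the $TT^*$ argument. The second follows from Plancherel's theorem. Indeed, the map $(\xi,\xi')\mapsto(\xi-\xi',\omega(\xi)-\omega(\xi'))$ is injective off the diagonal, with Jacobian $\approx\lambda^{1/2}|\xi-\xi'|$.

By \eqref{E1}, we can divide $[0,T]$ into $O(\lambda^{1/2+3b})$ intervals on which $F_I$ and $F_J$ are $O_{L^1L^2}(c_\lambda)$. On each of them, Duhamel's formula and \eqref{B1} give the free bounds, with factors $c_\lambda$ and $c_\lambda^2$. It remains to sum the fourth powers and the squares, respectively.
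\end{proof}

\subsection{The interaction Morawetz estimate}
\begin{lemma}\label{l:mor}
Let $I$ be a window at a large frequency $\lambda$.
\begin{enumerate}
\item If $u_J$ is transversal to $u_I$ and has frequency $\mu\in(\lambda^\gamma,\lambda]$, then
\[
\|v_Iv_J^{x_0}\|_{L^2L^2}\lesssim\lambda^{-\frac34+2b}c_\mu c_\lambda .
\]
\item If $\mu\le\lambda^\gamma$, then $\|v_IU_\mu^{x_0}\|_{L^2L^2}\lesssim\lambda^{-\frac9{16}+}c_\mu c_\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{veq}, $\partial_t|v_I|^2+\partial_xj_I=r_I$. Here $j_I$ is the quadratic form in $(v_I,\bar v_I)$ with symbol $(\omega(\xi)-\omega(\xi'))/(\xi-\xi')$. Localizing this symbol to a square of side $2\kappa|\xi_I|$, we see that
\[
j_I=\omega'(\xi_I)|v_I|^2+\kappa|\xi_I|^{\frac32}L(v_I,\bar v_I),
\]
where the total variation of the measure in $L$ is bounded by an absolute constant.

(1) Let
\[
\mathcal I(t)=\iint_{x>x'}|v_I(x)|^2|v_J^{x_0}(x')|^2\,dx\,dx',\qquad X=\sup_{x_0}\|v_Iv_J^{x_0}\|^2_{L^2L^2}<\infty .
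\]
Then $\mathcal I\lesssim c_\mu^2c_\lambda^2$, and
\[
\frac{d\mathcal I}{dt}=\int j_I|v_J^{x_0}|^2-|v_I|^2j_J^{x_0}\,dx+\int r_I\Big(\int_{-\infty}^x|v_J^{x_0}|^2\Big)dx+\int r_J^{x_0}\Big(\int_x^\infty|v_I|^2\Big)dx .
\]
We integrate in time, apply \eqref{E3} to the last two terms, and take the supremum over $x_0$. This gives
\[
|\omega'(\xi_I)-\omega'(\xi_J)|\,X\le C\kappa\lambda^{\frac32}X+O(\lambda^{4b}c_\mu^2c_\lambda^2).
\]
By transversality, $|\omega'(\xi_I)-\omega'(\xi_J)|\ge c\sqrt\kappa\,\lambda^{3/2}$. Both $c$ and $C$ are absolute, so for small $\kappa$ the first term on the right is absorbed.

(2) By Lemma \ref{l:energy}, $\|U_\mu(t)-U_\mu(t')\|_{L^2}\lesssim\mu^3|t-t'|^{3/5}$. Extend $U_\mu$ in time as before, and let $w$ be its mollification at the time scale $\lambda^{-15/16}$. Then
\[
\|U_\mu-w\|_{L^\infty L^\infty}\lesssim\lambda^{-\frac9{16}+},\qquad\|\partial_t|w|^2\|_{L^1L^1}\lesssim\lambda^{\frac38+}.
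\]
We repeat the argument with $w$ in place of $v_J$, with zero flux and with source $\partial_t|w|^2$. This gives $\|v_Iw^{x_0}\|_{L^2L^2}^2\lesssim\lambda^{-3/2+3/8+}c_\lambda^2$. Since $c_\mu\ge\lambda^{-s\gamma}$, the claim follows.
\end{proof}

\subsection{Closing the bootstrap}
\begin{proof}[Proof of Proposition \ref{p:boot}]
At large frequency, each wave is, up to conjugation, either the correction $q_\lambda$ or $u_I=v_I-\mathcal C_I$. So \eqref{B1better} follows from \eqref{E2} and \eqref{C1}. For the other three bounds it suffices to gain a negative power of $\lambda$.

For \eqref{B2} we use Lemma \ref{l:str} and \eqref{C1}. Next, by \eqref{C1} and \eqref{B2}, the product of a correction at frequency $\approx\lambda$ with a wave or a correction at frequency $\mu\lesssim\lambda$ is
\begin{equation}\label{easy}
O_{L^2L^2}(\lambda^{-\frac23+b}c_\mu c_\lambda).
\end{equation}
Together with Lemma \ref{l:str}, this improves \eqref{B4}.

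For \eqref{B3}, the bound \eqref{easy} settles the case $U_\lambda=q_\lambda$, and allows us to exchange $u_I$ and $v_I$ freely. If $\mu\le\lambda^\gamma$, we apply Lemma \ref{l:mor}(2) and use $\frac9{16}>\beta$. If $\mu>\lambda^\gamma$, then $U_\mu$ is $q_\mu$ or $v_J-\mathcal C_J$. For $v_J$ we apply Lemma \ref{l:mor}(1). For $q_\mu$ and $\mathcal C_J$ we apply \eqref{C2}, which gains $\lambda^{-\gamma/10}$.
\end{proof}

\section{The proof of global regularity}\label{s:proof}
\begin{proof}[Proof of Theorem \ref{t:apriori}]
By \eqref{basic}, there is $K_0=K_0(E,g,\sigma)\ge1$ such that all waves satisfy
\[
\|U_\lambda(t)\|_{L^2}\le K_0\min(1,\A_s(t)\lambda^{-s}).
\]
Take $K=4K_0$, let $\lambda_0$ be given by Proposition \ref{p:boot}, and put $A=\lambda_0^s+\A_s(0)$.

For $\lambda\le\lambda_0$ we have $c_\lambda=1$, so \eqref{B1} holds with constant $K_0$. By Bernstein's and H\"older's inequalities, \eqref{B2}--\eqref{B4} hold for these $\lambda$ with an extra factor $\frac12$, provided that $T\le T_0(s,E,g,\sigma)$. Hence, by Proposition \ref{p:boot}, if \eqref{B1}--\eqref{B4} hold on $[0,T]$ with $T\le T_0$, then all four hold with an extra factor $\frac12$.

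They hold with this factor for $T=0$. The best constants in them depend continuously on $T$, because the solution is smooth and $c_\lambda\ge\lambda^{-s}$. Therefore they hold up to time $T_0$, as long as the solution exists. In particular,
\[
\A_s(t)\lesssim A\lesssim1+\A_s(0),\qquad0\le t\le T_0 .
\]
Since the energy is conserved, we can iterate this bound. Negative times follow from the symmetry $(t,\psi)\mapsto(-t,-\psi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
Proposition \ref{p:local} below gives a unique maximal smooth solution. On bounded time intervals, Theorem \ref{t:apriori} bounds $\eta$ and $\psi_x$ in every $H^s$, and \eqref{basic} bounds $\psi$ in $H^{-2}$. So all Sobolev norms stay bounded. By Proposition \ref{p:local}, the solution is global.
\end{proof}

\appendix
\section{Local theory for smooth solutions}\label{s:local}
We adapt the usual argument for water waves \cite{La,ABZ1}. Put $\|(\eta,\psi)\|_s=\|u\|_{H^s}+\|\psi_1\|_{L^2}$. This is equivalent to the norm of $H^{s+2}\times H^{s+1/2}$.

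\begin{proposition}\label{p:local}
For data in $H^\infty\times H^\infty$, the system \eqref{HW} has a unique smooth solution on a time interval which depends only on a bound for $\|(\eta_0,\psi_0)\|_{10}$.
\end{proposition}
\begin{proof}
\textbf{(1) A linear estimate.}
Let $V,B$ be real and bounded in $W^{4,\infty}$, with $B_t$ bounded. Let $\Pi$ be the identity or the sharp projection $\Pi_n$ to $|\xi|\le n$. Suppose that $w=\Pi w$ solves
\[
(\partial_t+i\omega(D))w=\Pi(-Vw_x-B|D|\bar w+f).
\]
Let $a(\xi)$ be $|\xi|/\omega(\xi)$, smoothly cut off to frequencies so large that
\[
\mathcal F(w)=\|w\|_{L^2}^2+\Im\int B\,\bar w\,a(D)\bar w\,dx
\]
is within a factor $2$ of $\|w\|_{L^2}^2$. The derivative of the first term contains $-2\Re\int B\bar w|D|\bar w\,dx$. The contribution of $\omega(D)$ to the derivative of the second term cancels it up to $O(\|w\|_{L^2}^2)$, since $[\omega(D),B]a(D)$ is bounded. The transport term is integrated by parts, and all other terms are bounded because $a$ has order $-\frac32$. Thus
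\begin{equation}\label{lin}
\frac d{dt}\mathcal F(w)\lesssim\|w\|_{L^2}^2+\|f\|_{L^2}^2 .
\end{equation}

\textbf{(2) Tame bounds.}
In this step constants depend on $s\ge10$ and on $\|(\eta,\psi)\|_{10}$. Take $\gamma=\frac1{10}$ in \eqref{Ydef}. By \eqref{DN}, $h$, $h_x$ and $W-W_{\le\nu}$ are $O_{L^\infty}(\lambda^{-7})$. In each term of \eqref{taylor} some factor $h$ or $W$ has frequency $\gtrsim\lambda$, and we put it in $L^2$. This gives
\[
\|P^+Q_\lambda+P^+P_\lambda\partial_x(YW_{\le\nu}\eta)\|_{L^2}\lesssim\lambda^{-5}\sum_{\mu\gtrsim\lambda}\big(\|\eta_\mu\|_{L^2}+\|W_\mu\|_{L^2}\big)+\lambda^{-s-3}.
\]
Hence $\|Q\|_{H^{s+1}}\lesssim1+\|u\|_{H^s}+\|W\|_{H^{s-3}}$. By interpolation,
\[
\|Q\|_{H^{s+1}}+\|W\|_{H^{s-1/2}}\lesssim1+\|u\|_{H^s}.
\]
By Bony's paralinearization theorem, $W^2/(1+i\eta_x)$ differs from the paraproduct $2T_RW^0$ by $O_{H^{s+1/2}}(1+\|u\|_{H^s})$. Also, $YW_{\le\nu}$ is uniformly Lipschitz and equals $R+O_{L^\infty}(\lambda^{-7})$. Commuting as in \eqref{lowhigh}, we obtain
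\[
P_\lambda N=-V\partial_xu_\lambda-B|D|\bar u_\lambda+f^{(\lambda)},\qquad\sum_\lambda\lambda^{2s}\|f^{(\lambda)}\|_{L^2}^2\lesssim1+\|u\|_{H^s}^2 .
\]

Now apply $\Pi_n$ to the data and to the nonlinear terms of \eqref{HW}. By \eqref{DN} and \eqref{shape}, the result is a locally Lipschitz ordinary differential equation in $\Pi_nL^2\times\Pi_nL^2$. The same two facts show that $\|(\eta,\psi)\|_{10}$ controls $B_t$ in $L^\infty$ and $\partial_t\psi_1$ in $L^2$. We apply \eqref{lin} to each $u_\lambda$ and sum. For $s=10$, this gives a time of existence and a bound which are independent of $n$. Gronwall's inequality then gives uniform bounds for every $s$ on the same interval.

\textbf{(3) Differences.}
For $\eta$ in a bounded subset of $H^\infty$, the function $h$ decays faster than any power of $\lambda$ in $W^{1,\infty}$. So Lemma \ref{l:taylor} shows that $G(\eta)-|D|$ maps $H^{1/2}$ to $H^2$. By \eqref{shape}, the variations in a direction $(\dot\eta,\dot\psi)$ with $\|(\dot\eta,\dot\psi)\|_0=1$ are
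\[
\dot Q=-|D|(B\dot\eta)-\partial_x(V\dot\eta)+O_{H^2}(1),\qquad\Big(\frac{W^2}{1+i\eta_x}\Big)^{\cdot}=2R\dot W^0+O_{H^{1/2}}(1).
\]
Hence $\dot N=-V\dot u_x-B|D|\bar{\dot u}+O_{L^2}(1)$. We integrate this along the segment joining two solutions. Their difference then solves the linear equation of Step (1), with $\Pi$ the identity and with $V,B$ averaged over the segment. The source, and the time derivative of the difference of the functions $\psi_1$, are controlled by the $\|\cdot\|_0$ norm of the difference. So \eqref{lin} gives uniqueness.

The approximate solutions solve \eqref{HW} up to errors $O(n^{-1})$ in every $H^s$. By the same estimate, they form a Cauchy sequence for $\|\cdot\|_0$. By interpolation, they converge in every $H^s$ to a smooth solution.
\end{proof}

\end{document}
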